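\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\cJ{{\mathcal J}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\eps{\varepsilon}

\begin{document}

\title{The deletion channel:\\ variational characterization of the optimal source\\ and of the dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the binary \emph{deletion channel}, which removes each transmitted letter independently with probability $d$ and closes up the gaps. Its capacity $C$ is the value of a \emph{variational formula} over stationary sources. We prove that, for every $d\in(0,1)$, this formula has exactly one maximizer, and we draw three conclusions. First, the largest code of length $n$ with error probability $\eps$ has logarithmic size $nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n)$, with a \emph{dispersion} $V\in(0,\infty)$ that does not depend on $\eps$. Second, $C$ is continuously differentiable in $d$. Third, the maximizer is not a Markov chain of any order, is not a function of a finite Markov chain, and does not have independent runs. Consequently there is a strict \emph{gap} between $C$ and the best rate in each of the standard families of sources. The argument for the gap parallels the variational treatment of random polymers by den Hollander and Opoku.

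\medskip\noindent
{\it AMS subject classifications.} 94A24, 94A40, 60F05.
\end{abstract}

\section{Introduction and main results}

\subsection{The model}

{\bf 1.\ Channel.} A \emph{word} is a finite, possibly empty, string of letters from $\{0,1\}$. We write $|x|$ for the length of $x$ and $xx'$ for concatenation. Fix $d\in(0,1)$ and put $p=1-d$. The channel retains each letter of $x$ independently with probability $p$. The retained letters, in their original order, form the output $Y_x$, whose law is
\begin{equation}\label{W}
W_x(y)=\binom xy\,p^{|y|}d^{|x|-|y|}.
\end{equation}
Here $\binom xy$ counts the occurrences of $y$ as a subsequence of $x$. In other words, a renewal process with geometric increments cuts the input into words, and the receiver sees only the last letter of each. We always couple outputs so that $Y_{xx'}=Y_xY_{x'}$.

\medskip\noindent
{\bf 2.\ Codes.} Let $M(n,\eps)$ be the largest number of words of length $n$ that can be decoded from the output with error probability at most $\eps\in(0,1)$. Our results hold for both the average and the maximal error probability.

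\medskip\noindent
{\bf 3.\ Sources.} Let $\cP$ be the set of shift-invariant laws of sequences $(X_i)_{i\in\mathbb Z}$ of letters, with the weak topology. The \emph{empirical process} $\hat P_x\in\cP$ of a word $x$ is the law of a uniformly chosen shift of the periodic extension of $x$.

\medskip\noindent
{\bf Key examples:} The class $\cF_k$ of \emph{finite-state sources} consists of the laws of $(f(Z_i))_{i\in\mathbb Z}$, where $Z$ is a stationary Markov chain on $k$ states and $f$ takes values in $\{0,1\}$. A Markov chain of order $r$ lies in $\cF_{2^r}$. The class $\cG$ of sources with \emph{independent runs} consists of the stationary laws under which the maximal runs of $0$'s and of $1$'s have independent lengths, with one law of finite mean for each letter.

\subsection{Capacity and information density}

Logarithms are natural, and $H$, $I$, $D$ denote entropy, mutual information and relative entropy. For a random word $X$ put $J(X)=I(X;Y_X)$. Let $C_n$ be the maximum of $J(X)$ over random words of length $n$. The \emph{capacity} is $C=C(d)=\lim_{n\to\infty}C_n/n$. By Dobrushin \cite{Do} and Ahlswede and Wolfowitz \cite{AW},
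\begin{equation}\label{first}
\log M(n,\eps)=nC+o(n),
\end{equation}
and by Mitzenmacher and Drinea \cite{MD}, $C\geq\frac19(1-d)\log2>0$.

For $P\in\cP$ put $J_n(P)=J(X_1\cdots X_n)$ and $\cJ(P)=\lim_{n\to\infty}J_n(P)/n$. The capacity is given by the variational formula
\begin{equation}\label{var}
C=\max_{P\in\cP}\cJ(P),
\end{equation}
which goes back to \cite{Do} and is reproved in Lemma~\ref{exist}.

Let $X_n^*$ be any random word of length $n$ with $J(X_n^*)=C_n$, and let $Q_n^*$ be the law of its output $Y$. The associated \emph{information density} is
\begin{equation}
i_n=\log\frac{W_{X_n^*}(Y)}{Q_n^*(Y)}.
\end{equation}

\subsection{Main results}

Our first theorem shows that \eqref{var} singles out one source.

\begin{theorem}\label{unique}
For every $d\in(0,1)$ there is exactly one $P^*\in\cP$ with $\cJ(P^*)=C$. It is ergodic and depends continuously on $d$. If $X^{(n)}$ are random words of length $n$ with $J(X^{(n)})/n\to C$ along some sequence of values of $n$, then $\hat P_{X^{(n)}}\to P^*$ in probability along that sequence.
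\end{theorem}

The second theorem identifies the next term in \eqref{first}. Write $\Phi$ for the standard normal distribution function.

\begin{theorem}\label{disp}
Let $d\in(0,1)$.\\
(i) The limit $V=\lim_{n\to\infty}\frac1n\Var(i_n)$ exists, lies in $(0,\infty)$, does not depend on the choice of $X_n^*$, and is continuous in $d$.\\
(ii) For every $\eps\in(0,1)$,
\begin{equation}\label{second}
\log M(n,\eps)=nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n).
\end{equation}
\end{theorem}

The third theorem excludes the key examples.

\begin{theorem}\label{notmarkov}
For every $d\in(0,1)$, $P^*\notin\cG$ and $P^*\notin\cF_k$ for all $k$.
\end{theorem}

We add two corollaries, one on restricted variational formulas and one on the capacity curve.

\begin{corollary}\label{gap}
For every $d\in(0,1)$ and every $k$,
\[
\sup_{P\in\cF_k}\cJ(P)<C,\qquad \sup_{P\in\cG}\cJ(P)<C.
\]
\end{corollary}

\begin{corollary}\label{smooth}
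The map $d\mapsto C(d)$ is continuously differentiable on $(0,1)$, and
\[
V\geq d(1-d)\,C'(d)^2\geq\frac{d}{1-d}\,C(d)^2.
\]
\end{corollary}

\subsection{Discussion}

{\bf 1.} For memoryless channels the expansion \eqref{second} is due to Strassen \cite{St}; see also Hayashi \cite{Ha} and Polyanskiy, Poor and Verd\'u \cite{PPV}. There the coefficient comes from a single-letter formula, and it may take different values for $\eps<\frac12$ and $\eps>\frac12$ when the optimal input is not unique. For the deletion channel no single-letter formula is known (see the surveys \cite{Mi,CR}). Morozov and Duman \cite{MoDu} give bounds on $M(n,\eps)$ at finite $n$. To our knowledge the second-order term had not been identified for any $d\in(0,1)$, and neither had the uniqueness of $P^*$ been established.

\medskip\noindent
{\bf 2.} The classical lower bounds on $C$ evaluate or estimate $\cJ$ on the key examples: Markov chains in \cite{DG,CK}, independent runs in \cite{DM,RC}. Markov chains of growing order approach $C$ (Li and Tan \cite{LT}). The closest earlier result on the optimal source is by Kanoria and Montanari \cite{KM}. They show that, as $d\downarrow0$, a source in $\cG$ attains $C$ up to an error $d^{3-o(1)}$, while first-order Markov chains lose an amount of order $d^2$. Corollary~\ref{gap} shows that there is a loss for $\cG$ as well, and for every Markov order, at every $d$.

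\medskip\noindent
{\bf 3.} Our description of the channel in terms of words follows den Hollander and Opoku \cite{dHO}, who build on \cite{BGdH,CdH,BdHO}. They view a polymer as a letter sequence cut into words by a renewal process, and express its free energy through a variational formula over stationary laws. They obtain a strict gap by showing that the unrestricted formula has a unique maximizer, which lies outside a closed set of admissible laws \cite[Lemma 4.1]{dHO}. They also read off typical behavior from the formula. Corollary~\ref{gap} and the last statement of Theorem~\ref{unique} parallel these steps, but we do not use their large deviation principle. Their unrestricted maximizer is explicit, whereas $P^*$ is not, so both uniqueness and exclusion need other arguments.

\medskip\noindent
{\bf 4.} These arguments rest on one quantity: the entropy of the position of a cut once two outputs have been glued together. Between two different ergodic sources a cut is visible, and its position carries extra information. This gives Theorem~\ref{unique}. Inside a periodic word a cut is invisible even to a receiver who knows the input, and this produces a logarithmic term that the key examples cannot compensate. This gives Theorem~\ref{notmarkov}. In all cases the entropy of a cut is at most logarithmic, which is small on the scale $\sqrt n$ of Theorem~\ref{disp}.

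\medskip\noindent
{\bf 5.} Several further ideas are borrowed. Revealing cuts to the receiver is standard \cite{Do,FD}. The proof of uniqueness is a version of the Landau--Lifshitz argument against phase coexistence in one dimension (see Simon and Sokal \cite{SS}). Concentration for log-Lipschitz output laws is used by Polyanskiy and Verd\'u \cite{PV}. Inequality \eqref{cascade} is due to Rahmati and Duman \cite{RD}. The independence of the output runs of a source in $\cG$ is used in \cite{DM}.

\medskip\noindent
{\bf 6.} We do not compute $C$, $V$ or $P^*$, and we have no rate for the error term in \eqref{second}. Our results do not decide whether $C$ is convex or analytic in $d$.

\subsection{Outline}

Section~\ref{S2} collects basic inequalities. Theorem~\ref{unique} is proved in Section~\ref{S3}. Section~\ref{S4} contains the key variance estimate, from which Theorem~\ref{disp}(i) and Corollary~\ref{smooth} follow. Theorem~\ref{disp}(ii) is proved in Section~\ref{S5}. Section~\ref{S6} treats Theorem~\ref{notmarkov} and Corollary~\ref{gap}, with two technical lemmas deferred to Appendices~\ref{appA}--\ref{appB}. The letter $c$ denotes positive constants that may change from line to line.

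\section{Cutting and glueing words}\label{S2}

We use three textbook facts.
\begin{itemize}
\item[(F1)] A random variable with values in $\{0,1,\dots\}$ and mean $m$ has entropy at most $1+\log(1+m)$.
\item[(F2)] Let $\cX$ be a finite set of words, and let ${\rm Cap}(\cX)$ be the maximum of $J(X)$ over $\cX$-valued $X$. All maximizers have the same output law $Q$, and $D(W_x\|Q)\leq{\rm Cap}(\cX)$ for all $x\in\cX$, with equality on the support of every maximizer \cite[Section 4.5]{Ga}.
\item[(F3)] Let $\gamma>0$. For every input with information density $i$, there is a code with $M$ words and maximal error probability at most $\P(i\leq\log M+\gamma)+e^{-\gamma}$. Conversely, for every law $Q$, every code with $M$ words of length $n$ has average error probability at least
\[
\min_{|x|=n}\P\Big(\log\frac{W_x(Y_x)}{Q(Y_x)}\leq\log M-\gamma\Big)-e^{-\gamma}.
\]
These are the bounds of Feinstein and Wolfowitz; see \cite{PPV}.
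\end{itemize}

\begin{lemma}\label{cut}
Let ${\bf U}=(U_1,\dots,U_k)$ be random words of finite mean length, with outputs ${\bf Y}=(Y_{U_1},\dots,Y_{U_k})$. Put $X=U_1\cdots U_k$ and $T_j=|Y_{U_1\cdots U_j}|$. Then
\begin{equation}\label{cuteq}
I({\bf U};{\bf Y})-H(T_1,\dots,T_{k-1}\mid Y_X)\leq J(X)\leq I({\bf U};{\bf Y})\leq\sum_{j=1}^kJ(U_j).
\end{equation}
The last inequality is an equality when the $U_j$ are independent.
\end{lemma}

\begin{proof}
The law of $Y_X$ given ${\bf U}$ depends only on $X$, so $J(X)=I({\bf U};Y_X)$. Knowing ${\bf Y}$ is equivalent to knowing $Y_X$ and $T_1,\dots,T_{k-1}$. This gives the first two inequalities. The last is the usual bound for independent parallel channels.
\end{proof}

\begin{lemma}\label{size}
For all $n$ and all random words $U,U',U''$ of finite mean length,
\begin{align}
&nC\leq C_n\leq nC+\log(n+1),\label{Cn}\\
&J(U)\leq C\,\E|U|+1+2\log(1+\E|U|),\label{varlen}\\
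&|J(U'UU'')-J(U)|\leq C\,\E|U'U''|+c\log(2+\E|U'UU''|).\label{ends}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{cuteq}, $C_n$ is subadditive, so $C_n\geq nC$. Glueing $k$ independent copies of $X_n^*$ gives $C_{kn}\geq kC_n-k\log(n+1)$, and $k\to\infty$ completes \eqref{Cn}. For \eqref{varlen}, use $J(U)\leq H(|U|)+\E\,C_{|U|}$, (F1) and Jensen's inequality. Finally, \eqref{ends} follows from \eqref{cuteq}, \eqref{varlen} and (F1), because $I({\bf U};{\bf Y})\geq J(U)$ for ${\bf U}=(U',U,U'')$.
\end{proof}

\section{Variational formula for the capacity}\label{S3}

\subsection{Existence of a maximizer}

By \eqref{cuteq}, $J_n(P)$ is subadditive in $n$. Hence $\cJ=\inf_nJ_n/n\leq C$, and $\cJ$ is upper semi-continuous. It is also affine, because for a mixture of two laws $J_n$ differs from the corresponding average by at most $\log2$. In particular, every maximizer $P$ satisfies
\begin{equation}\label{Jnlb}
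J_n(P)\geq nC\qquad\text{for all }n.
\end{equation}

\begin{lemma}\label{exist}
If $|X^{(n)}|=n$ and $J(X^{(n)})/n\to C$, then every limit point $P$ of $\E\hat P_{X^{(n)}}$ satisfies $\cJ(P)=C$. In particular, \eqref{var} holds.
\end{lemma}

\begin{proof}
Fix $k$. Cut $X^{(n)}$ into blocks of length $k$ and two shorter end pieces, and apply \eqref{cuteq}. Sum over the $k$ possible offsets. Since mutual information is concave in the input law,
\[
kJ(X^{(n)})\leq nJ_k\big(\E\hat P_{X^{(n)}}\big)+2k^2\log2.
\]
Thus $J_k(P)\geq kC$ for all $k$.
\end{proof}

\subsection{The output determines the source}

For $P\in\cP$ let $Q_P$ be the law of the infinite output $Y_1Y_2\cdots$ of $X_1X_2\cdots$. For a law $Q$ on infinite sequences, $Q[v]$ denotes the probability of starting with the word $v$.

\begin{lemma}\label{inj}
The map $P\mapsto Q_P$ is injective.
\end{lemma}

\begin{proof}
For $n_1,\dots,n_k\geq1$ put $a(n_1,\dots,n_k)=\E(X_0X_{n_1}X_{n_1+n_2}\cdots X_{n_1+\dots+n_k})$. These moments and $\E X_0=\E Y_1$ determine $P$. The input distance between two retained letters that are $m$ apart in the output is negative binomial. Therefore
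\[
\E(Y_1Y_{1+m_1}\cdots Y_{1+m_1+\dots+m_k})=\sum_{n_1,\dots,n_k}a(n_1,\dots,n_k)\prod_{j=1}^k\binom{n_j-1}{m_j-1}p^{m_j}d^{n_j-m_j}.
\]
Up to the factors $p^{m_j}$, these numbers are the Taylor coefficients at $(d,\dots,d)$ of $\sum a(n_1,\dots,n_k)\prod_jz_j^{n_j-1}$. This function is analytic in the unit polydisc, so they determine $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{unique}}

\begin{proof}
We argue in four steps.

\medskip\noindent
{\bf 1.} The maximizers form a non-empty compact face of $\cP$, whose extreme points are therefore ergodic. Suppose that there is more than one maximizer. By the Krein--Milman theorem there are two ergodic ones, $P_1\neq P_2$. By Lemma~\ref{inj} we may choose a word $v$ and a number $\theta$ with $Q_{P_1}[v]>\theta>Q_{P_2}[v]$.

Let $L_1,L_2,L_3$ be independent and uniform on $\{n+1,\dots,2n\}$, and put $L_4=7n-L_1-L_2-L_3\geq n$. Given $L=(L_1,\dots,L_4)$, let $U_1,\dots,U_4$ be independent words of these lengths, drawn from $P_1,P_2,P_1,P_2$ respectively. Put $X=U_1U_2U_3U_4$ and $K_j=|Y_{U_j}|$.

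\medskip\noindent
{\bf 2.} Since $\E(L_j-K_j/p)^2\leq cn$, we have $H(L_j\mid K_j)\leq\frac12\log n+c$. The pairs $(L_j,K_j)$, $j\leq3$, are independent. Using \eqref{Jnlb}, we get
\begin{equation}\label{gain}
I({\bf U};{\bf Y})=I(L;{\bf Y})+I({\bf U};{\bf Y}\mid L)\geq\sum_{j=1}^3I(L_j;K_j)+7nC\geq7nC+\tfrac32\log n-c.
\end{equation}

\medskip\noindent
{\bf 3.} We show that $H(T_j\mid Y_X)=o(\log n)$. Put $b=\lceil pn/4\rceil$. Revealing the interval $[ib,(i+1)b)$ that contains $T_1$ costs entropy at most $c$. Let $S_k$ be the number of occurrences of $v$ in $Y_X$ that start at positions $\leq k$, minus $\theta k$.

An ergodic source is jointly ergodic with the i.i.d.\ retention variables. Hence, when the output of $P_j$ is read forwards or backwards from a fixed input position, the frequency of $v$ converges a.s.\ to $Q_{P_j}[v]$. Moreover, $K_1,K_2\geq pn/2$ with probability tending to one. So there is a function $\eta(r)\to0$ such that, with probability at least $1-\eta(r)-o(1)$,
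\[
S_k<S_{T_1}\qquad\text{whenever }r<|k-T_1|\leq b.
\]
On this event the maximum of $S$ over the revealed interval is attained within distance $r$ of $T_1$. Therefore
\[
H(T_1\mid Y_X)\leq c+\log(2r+1)+(\eta(r)+o(1))\log(7n+1).
\]
As $r$ is arbitrary, this is $o(\log n)$. The same argument applies to $T_3$, and with a minimum of $S$ to $T_2$.

Now \eqref{cuteq} and \eqref{gain} give $C_{7n}\geq7nC+(\frac32-o(1))\log n$, contradicting \eqref{Cn}. Hence the maximizer $P^*$ is unique and ergodic.

\medskip\noindent
{\bf 4.} By \eqref{Cn}, $C$ is a uniform limit of continuous functions of $d$. Since $J_k(P)$ is jointly continuous in $(P,d)$, the bound \eqref{Jnlb} passes to limits. So every limit point of $P^*(d')$ as $d'\to d$ equals $P^*(d)$.

Finally, let $J(X^{(n)})/n\to C$. By Lemma~\ref{exist}, every limit point of the laws of $\hat P_{X^{(n)}}$ is a probability measure on $\cP$ with barycenter $P^*$. Since $P^*$ is an extreme point of $\cP$, this measure is the point mass at $P^*$.
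\end{proof}

\section{Key lemma and proofs of Theorem~\ref{disp}(i) and Corollary~\ref{smooth}}\label{S4}

In this section $c$ is an absolute constant and $c_k$ depends on $k$ only. Neither depends on $d$.

\subsection{Reference laws}

We know nothing about the regularity of $Q_n^*$, so we replace it by a law that is both regular and compatible with glueing.

Let $\cY_n$ be the set of words of length at most $n$. Join two of them when one arises from the other by deleting a letter, and let $e$ be the graph distance. All degrees are at most $3n$. For a law $Q$ on $\cY_n$, let $Q^\flat$ be the law proportional to
\[
y\mapsto\sum_{y'}Q(y')\,(6n)^{-e(y,y')}.
\]
The normalizing constant is at most $2$. Thus $Q^\flat\geq\frac12Q$, and $\log Q^\flat$ is Lipschitz with constant $\log(6n)$.

\begin{lemma}\label{conc}
For $|x|=n$ and every law $Q$ on $\cY_n$, the variable $\zeta=\log[W_x(Y_x)/Q^\flat(Y_x)]$ satisfies $\|\zeta-\E\zeta\|_4\leq c\sqrt n\log(2n)$.
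\end{lemma}

\begin{proof}
Changing one of the $n$ retention variables moves $Y_x$ to a neighbor. So the bounded differences inequality gives the claim for $\log[W_x^\flat(Y_x)/Q^\flat(Y_x)]$. The remaining term $\log[W^\flat_x(Y_x)/W_x(Y_x)]$ is at least $-\log2$, and its exponential has mean at most $1$. Its fourth moment is therefore bounded.
\end{proof}

Let $R*R'$ denote the law of the concatenation of independent words with laws $R$ and $R'$. Define $R_1=(Q_1^*)^\flat$ and, for $n\geq2$,
\[
R_n=\Big(\frac12Q_n^*+\frac1{2(n-1)}\sum_{k=1}^{n-1}R_k*R_{n-k}\Big)^{\flat}.
\]
Then
\begin{equation}\label{Rprop}
R_n\geq\tfrac14Q_n^*,\qquad R_n(yy')\geq\tfrac1{4n}R_k(y)R_{n-k}(y').
\end{equation}
For $|x|=n\geq1$ define a modified information density and its \emph{deficit} by
\[
\iota(x)=\log\frac{W_x(Y_x)}{R_n(Y_x)},\qquad \delta(x)=nC+\log(4n+4)-\E\iota(x).
\]
By (F2), \eqref{Cn} and \eqref{Rprop}, $\delta(x)\geq0$. For non-empty words $x,x'$ define the \emph{defect} of the cut between them by
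\[
\xi=\xi(x,x')=\iota(x)+\iota(x')-\iota(xx').
\]

\begin{lemma}\label{defect}
With $n=|xx'|$ and $\xi^-=\max(-\xi,0)$,
\begin{align}
&\E\xi^-\leq c\log(2n),\label{neg}\\
&\delta(x)+\delta(x')+\E|\xi|\leq\delta(xx')+c\log(2n),\label{tele}\\
&\Var(\xi)\leq c\,(n\,\E|\xi|)^{2/3}\log^{4/3}(2n).\label{varxi}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Rprop}, $\E e^{-\xi}\leq4n\sum_{y,y'}W_{xx'}(yy')\leq4n(n+1)$. This gives \eqref{neg}. By the definition of $\delta$,
\[
\E\xi\leq\delta(xx')-\delta(x)-\delta(x')+\log(4n+4),
\]
and \eqref{tele} follows from $\E|\xi|=\E\xi+2\E\xi^-$. For \eqref{varxi}, apply H\"older's inequality $\E Z^2\leq(\E|Z|)^{2/3}(\E Z^4)^{1/3}$ to $Z=\xi-\E\xi$, and use Lemma~\ref{conc}.
\end{proof}

\subsection{The key lemma}

Put $v(x)=\Var(\iota(x))$ and $\kappa(x)=\Cov(\iota(x),|Y_x|)$. By Lemma~\ref{conc},
\begin{equation}\label{crude}
v(x)+|\kappa(x)|\leq c\,|x|\log^2(2|x|).
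\end{equation}
For $P\in\cP$ let $v_k(P)$ and $\kappa_k(P)$ be the $P$-averages of $v(X_1\cdots X_k)/k$ and $\kappa(X_1\cdots X_k)/k$. The next lemma says that for words with a small deficit the variance is determined by local statistics.

\begin{lemma}\label{key}
If $|x|=n\geq2k$ and $\delta(x)\leq n^{1/4}$, then $v(x)\leq cn$ and
\[
\Big|\frac{v(x)}n-v_k(\hat P_x)\Big|+\Big|\frac{\kappa(x)}n-\kappa_k(\hat P_x)\Big|\leq c\,k^{-1/16}+c_k\,n^{-1/2}.
\]
\end{lemma}

\begin{proof}
We argue in three steps.

\medskip\noindent
{\bf 1.} Fix an offset $s\in\{0,\dots,k-1\}$, and write $x=u\,x_1\cdots x_m\,u'$ with $|u|=s$, $|x_i|=k$ and $|u'|<k$. First cut off $u$ and $u'$, if they are non-empty. Then cut the rest dyadically. The groups of level $j\geq1$ consist of $2^j$ consecutive blocks $x_i$, except that the last group may be shorter. A group of level $j$ with more than $2^{j-1}$ blocks is cut after its first $2^{j-1}$ blocks.

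Put $\ell=2^jk$. There are at most $2n/\ell$ cuts of level $j$, and none unless $\ell<2n$. The difference $\sum_i\iota(x_i)-\iota(x)$ equals the sum of the defects of all cuts, minus the terms $\iota(u)$, $\iota(u')$ of the end pieces.

\medskip\noindent
{\bf 2.} Sum \eqref{tele} over the initial cuts and over the cuts of level at least $j$. The deficits telescope and are non-negative, so
\[
\sum_{\text{level }j}\E|\xi|\leq n^{1/4}+c\log(2n)+c\sum_{j'\geq j}\frac{n}{2^{j'}k}\log(2^{j'+1}k)\leq c\,n\,\ell^{-3/4}.
\]
Defects of the same level are independent. By \eqref{varxi} and H\"older's inequality, their sum has variance at most
\[
c\,\ell^{2/3}\log^{4/3}(2\ell)\,\Big(\frac{2n}\ell\Big)^{1/3}\big(n\,\ell^{-3/4}\big)^{2/3}\leq c\,n\,\ell^{-1/8}.
\]
Similarly, each initial cut has a defect with variance at most $cn^{7/8}\leq cnk^{-1/8}$. Adding standard deviations over the levels, we obtain
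\begin{equation}\label{L2}
\Var\Big(\iota(x)-\sum_{i=1}^m\iota(x_i)\Big)^{1/2}\leq c\sqrt n\,k^{-1/16}+c_k.
\end{equation}

\medskip\noindent
{\bf 3.} The variables $\iota(x_i)$ are independent. Taking $k=1$ in \eqref{L2} and using \eqref{crude}, we find $v(x)\leq cn$. For general $k$, since $\Var|Y_x|\leq n$, it follows from \eqref{L2} that
\[
\Big|v(x)-\sum_iv(x_i)\Big|+\Big|\kappa(x)-\sum_i\kappa(x_i)\Big|\leq c\,n\,k^{-1/16}+c_k\sqrt n.
\]
Average over $s$. Every window of length $k$ in $x$ occurs for exactly one offset, so the two sums become $nv_k(\hat P_x)$ and $n\kappa_k(\hat P_x)$, up to errors at most $c_k$.
\end{proof}

\subsection{Proofs of Theorem~\ref{disp}(i) and Corollary~\ref{smooth}}

\begin{proof}
We argue in three steps.

\medskip\noindent
{\bf 1.} The average of $D(W_{X_n^*}\|R_n)$ is at least $J(X_n^*)\geq nC$. Hence
\begin{equation}\label{smalldef}
\E\,\delta(X_n^*)\leq\log(4n+4),\qquad \P\big(\delta(X_n^*)>n^{1/4}\big)\leq c\,n^{-1/5}.
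\end{equation}
By Theorem~\ref{unique}, $\hat P_{X_n^*}\to P^*$ in probability. So Lemma~\ref{key} and \eqref{crude} give
\[
\limsup_{n\to\infty}\Big|\frac1n\E\,v(X_n^*)-v_k(P^*)\Big|\leq c\,k^{-1/16}.
\]
It follows that $v_k(P^*)$ is a Cauchy sequence. Its limit $V$ satisfies
\begin{equation}\label{Vk}
|V-v_k(P^*)|\leq c\,k^{-1/16},
\end{equation}
and $\frac1n\E\,v(X_n^*)\to V$. In the same way, $\kappa_k(P^*)$ and $\frac1n\E\,\kappa(X_n^*)$ have a common limit $\kappa^*$, and the latter sequence is bounded uniformly in $d$.

The laws $Q_k^*$ are continuous in $d$, by compactness and the uniqueness in (F2). Hence so are the strictly positive laws $R_k$, and by Theorem~\ref{unique} so are $v_k(P^*)$ and $\kappa_k(P^*)$. The convergence in $k$ is uniform in $d$, so $V$ and $\kappa^*$ are continuous.

\medskip\noindent
{\bf 2.} The difference $i_n-\iota(X_n^*)=\log[R_n(Y)/Q_n^*(Y)]$ is at least $-\log4$, and its exponential has mean at most $1$. Thus
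\begin{equation}\label{iiota}
\|i_n-\iota(X_n^*)\|_2\leq c.
\end{equation}
Given $X_n^*$, the means of $i_n$ and $|Y|$ are the constants $C_n$ and $np$, by (F2). Therefore
\[
\tfrac1n\Var(i_n)\to V,\qquad\tfrac1n\Cov(i_n,|Y|)\to\kappa^*,
\]
and the Cauchy--Schwarz inequality gives $(\kappa^*)^2\leq pd\,V$.

\medskip\noindent
{\bf 3.} For a fixed input $X$ of length $n$, \eqref{W} shows that the information density $i(x,y)=\log[\binom xy/\E\binom Xy]$ does not depend on $d$. Differentiating its mean, we get
\[
\frac{\partial}{\partial d}J(X)=-\frac{\Cov(i(X,Y_X),|Y_X|)}{pd}.
\]
For fixed $n$ the covariance is bounded uniformly in $X$ and $d$. So $C_n$ is locally Lipschitz in $d$, and $C_n'=-\Cov(i_n,|Y|)/(pd)$ wherever the derivative exists. Integrate over $d$, divide by $n$ and use dominated convergence. This shows that $C$ is continuously differentiable, with $C'=-\kappa^*/(pd)$. Hence $V\geq pd\,(C')^2$.

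For $\lambda\in(0,1)$, the channel with retention probability $\lambda p$ is the channel with retention probability $\lambda$ followed by the one with retention probability $p$. Data processing and \eqref{varlen} yield
\begin{equation}\label{cascade}
C(1-\lambda p)\leq\lambda\,C(1-p).
\end{equation}
Differentiating at $\lambda=1$ gives $-C'\geq C/p$. Thus $V\geq dC^2/p>0$.
\end{proof}

\section{Proof of Theorem~\ref{disp}(ii)}\label{S5}

Cut each word $x$ of length $n$ into $m=\lceil n^{0.4}\rceil$ blocks $x_1,\dots,x_m$, whose lengths differ by at most one. Put
\[
\Sigma(x)=\sum_{b=1}^m\iota(x_b),\qquad\Delta(x)=\sum_{b=1}^m\delta(x_b).
\]
The variable $\Sigma(x)-\iota(x)$ is a sum of $m-1$ defects. By \eqref{neg} and \eqref{tele}, uniformly in $x$,
\begin{align}
&\E\Sigma(x)=nC-\Delta(x)+O(n^{0.4}\log n),\label{meanS}\\
&\E\max\{\iota(x)-\Sigma(x),0\}=O(n^{0.4}\log n),\label{oneside}\\
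&\Delta(x)+\E|\iota(x)-\Sigma(x)|\leq\delta(x)+O(n^{0.4}\log n).\label{twoside}
\end{align}

\begin{lemma}\label{clt}
Let $x=x^{(n)}$ be words of length $n$ with $\Delta(x)\leq n^{0.51}$ and $\hat P_x\to P^*$. Then $(\Sigma(x)-\E\Sigma(x))/\sqrt{nV}$ converges in law to a standard normal variable.
\end{lemma}

\begin{proof}
At most $cn^{0.36}$ blocks have $\delta(x_b)>|x_b|^{1/4}$. Their total length is at most $cn^{0.96}$, so by \eqref{crude} they contribute $o(n)$ to $\Var\Sigma(x)$. Applying Lemma~\ref{key} to the other blocks, we find for every fixed $k$ that
\[
\Big|\frac1n\Var\Sigma(x)-v_k(\hat P_x)\Big|\leq c\,k^{-1/16}+o(1).
\]
By \eqref{Vk}, $\frac1n\Var\Sigma(x)\to V>0$. The summands are independent. By Lemma~\ref{conc} their fourth central moments add up to $O(n^{1.6}\log^4n)=o(n^2)$, so Lyapunov's theorem applies.
\end{proof}

We can now prove \eqref{second}.

\begin{proof}
{\bf 1.\ Lower bound.} By \eqref{smalldef} and Theorem~\ref{unique}, with probability tending to one the word $x=X_n^*$ has $\delta(x)\leq n^{1/4}$, and $\hat P_x$ lies in a neighborhood of $P^*$ that shrinks with $n$. For such $x$, \eqref{meanS} and \eqref{twoside} give
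\[
\Delta(x)=o(\sqrt n),\qquad\E\Sigma(x)=nC+o(\sqrt n),\qquad\E|\iota(x)-\Sigma(x)|=o(\sqrt n).
\]
By Lemma~\ref{clt} and \eqref{iiota}, $(i_n-nC)/\sqrt{nV}$ is asymptotically standard normal. The first part of (F3), with $\gamma=\log n$, gives the lower bound in \eqref{second}.

\medskip\noindent
{\bf 2.\ Words with atypical statistics.} For each neighborhood $U$ of $P^*$, the last statement of Theorem~\ref{unique} implies that
\[
\limsup_{n\to\infty}\tfrac1n{\rm Cap}\big(\{x\colon|x|=n,\ \hat P_x\notin U\}\big)<C.
\]
So we can let $U_n$ shrink to $\{P^*\}$ slowly enough that $\cX_n=\{x\colon|x|=n,\ \hat P_x\notin U_n\}$ satisfies ${\rm Cap}(\cX_n)\leq nC-n^{0.9}$ for large $n$. Let $\bar Q_n$ be the optimal output law for $\cX_n$ (any law on $\cY_n$ if $\cX_n$ is empty). By (F2),
\begin{equation}\label{atyp}
D(W_x\|\bar Q_n^\flat)\leq nC-n^{0.9}+\log2,\qquad x\in\cX_n.
\end{equation}

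\medskip\noindent
{\bf 3.\ Upper bound.} Put $Q=\frac12(R_n+\bar Q_n^\flat)$. We claim that, for every $t\in\mathbb R$ and every sequence of words $x=x^{(n)}$ of length $n$,
\begin{equation}\label{convclaim}
\liminf_{n\to\infty}\P\Big(\log\frac{W_x(Y_x)}{Q(Y_x)}\leq nC+t\sqrt{nV}\Big)\geq\Phi(t).
\end{equation}
After passing to a subsequence, one of three cases holds for all $n$.
\begin{itemize}
\item If $x\in\cX_n$, then the probability tends to one, by \eqref{atyp} and Lemma~\ref{conc}.
\item If $\Delta(x)>n^{0.51}$, then it also tends to one, by \eqref{meanS}, \eqref{oneside} and the bound $\Var\Sigma(x)\leq cn\log^2n$ from \eqref{crude}.
\item Otherwise Lemma~\ref{clt} applies, and \eqref{convclaim} follows from \eqref{meanS}, \eqref{oneside} and $\Delta(x)\geq0$.
\end{itemize}
The second part of (F3), with $\gamma=\log n$, now gives the upper bound in \eqref{second}.
\end{proof}

\section{Proofs of Theorem~\ref{notmarkov} and Corollary~\ref{gap}}\label{S6}

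\subsection{Key lemmas}

Suppose, to reach a contradiction, that $P^*\in\cF_k\cup\cG$. Then under $P^*$ the sequence $X_1X_2\cdots$ consists of a finite initial word followed by i.i.d.\ words, whose law $q$ has finite mean length $m_q$. For $\cG$, take words made of a run of $0$'s followed by a run of $1$'s. For $\cF_k$, the ergodicity of $P^*$ allows us to take $Z$ irreducible, and we cut at the visits of $Z$ to a fixed state.

Replace each word by a group of consecutive words, the group having size $j\geq0$ with probability $2^{-j-1}$. This does not change the law of the infinite concatenation. Both letters occur because $C>0$. So we may assume that there is a word $a$ containing both letters with
\[
q(a^j)>0\qquad\text{for all }j\geq0,
\]
where $a^j$ is the $j$-fold repetition of $a$ and $a^0$ is the empty word. From now on $c$ may depend on $d$, $q$ and $a$.

For a law $q'$ on words, let $X_N(q')$ be the concatenation of $N$ i.i.d.\ words with law $q'$. By the law of large numbers, $X_N(q)$ differs from $X_1\cdots X_{\lfloor Nm_q\rfloor}$ by end pieces of mean length $o(N)$. Hence \eqref{ends} gives
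\begin{equation}\label{JN}
J(X_N(q))=Nm_qC+o(N).
\end{equation}
Let $Q$ be the law of the output of the infinite concatenation of i.i.d.\ words with law $q$, and put $\phi(y)=-\log Q[y]$. Write $r_-(y)$ and $r_+(y)$ for the lengths of the first and the last run of $y$.

\begin{lemma}\label{addit}
For all words $u,v$, we have $\phi(u)\leq c(1+|u|)$ and
\[
|\phi(uv)-\phi(u)-\phi(v)|\leq c\,(1+r_+(u)+r_-(v)).
\]
\end{lemma}

\begin{lemma}\label{sync}
There are $\eta\in(0,\frac12)$, $c$ and $N_0$ with the following property. Let $N\geq N_0$ and $|q'-q|\leq\eta q$. Let $A$ be a concatenation of at least $\sqrt N$ i.i.d.\ words with law $q'$, and let $B$ be an independent random word with $\E|AB|\leq N^{1.1}$. Then
\[
H\big(|Y_A|\ \big|\ A,B,Y_{AB}\big)\leq c,\qquad H\big(|Y_B|\ \big|\ A,B,Y_{BA}\big)\leq c.
\]
\end{lemma}

These two lemmas are proved in Appendices~\ref{appA} and \ref{appB}. In contrast with Lemma~\ref{sync}, a cut inside a periodic word cannot be located.

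\begin{lemma}\label{period}
For all $\ell\geq1$, $2H(Y_{a^\ell})-H(Y_{a^{2\ell}})\geq\frac12\log\ell-c$.
\end{lemma}

\begin{proof}
The left-hand side equals $H(K\mid Y_{a^{2\ell}})$, where $K$ is the output length of the first half. Let $N_1$ and $N_2$ count the copies of $a$, in the first and the second half, that retain at least one letter. These are independent binomial variables with parameters $\ell$ and $1-d^{|a|}$.

Let $\mathcal L$ be the ordered list of the retention patterns of these $N_1+N_2$ copies. It determines the output. Given $N_1+N_2$, it is independent of $N_1$. Given $\mathcal L$, the variable $K$ is a strictly increasing function of $N_1$. Hence
\[
H(K\mid Y_{a^{2\ell}})\geq H(N_1\mid N_1+N_2)=2H(N_1)-H(N_1+N_2)=\tfrac12\log\ell+O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{notmarkov}}

\begin{proof}
We improve on $q$ by changing the frequencies of periodic words. Fix a large $\ell$ and put
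\[
q_t=q+t\,\big({\bf 1}_{\{a^{2\ell}\}}-2\cdot{\bf 1}_{\{a^{\ell}\}}+{\bf 1}_{\{a^0\}}\big).
\]
For $0\leq t\leq t_0(\ell)$ this is a law with mean length $m_q$, and
\[
|q_t-q|\leq\eta q,\qquad D(q_t\|q)\leq c_\ell\,t^2.
\]
Below, $c$ does not depend on $\ell$, $t$ or $N$. Put
\[
g(x)=\E\phi(Y_x)-H(Y_x),\qquad G_N(t)=\E\,g(X_N(q_t)),\qquad\rho(j)=\frac1{(j+1)(j+2)},
\]
so that $\rho$ is a law on $\{0,1,\dots\}$. We argue in three steps.

\medskip\noindent
{\bf 1.} We first show that
\begin{equation}\label{GJ}
-O(\log N)\leq G_N(t)-J(X_N(q_t))\leq c_\ell\,t^2N+O(\log N).
\end{equation}
Let $Y$ be the output of $X_N(q_t)$ and let $Q'$ be its law. The middle term equals $\E\log(Q'(Y)/Q[Y])$. The lower bound holds because $y\mapsto Q[y]\rho(|y|)$ is a law on words and $-\E\log\rho(|Y|)=O(\log N)$.

For the upper bound, continue $X_N(q_t)$ by i.i.d.\ words with law $q$. The infinite output $\tilde Y$ begins with $Y$, and its law $\tilde Q$ is equivalent to $Q$. Put
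\[
\Lambda=\frac{{\rm d}\tilde Q}{{\rm d}Q}(\tilde Y),\qquad\Lambda_j=\frac{\tilde Q[\tilde Y_1\cdots\tilde Y_j]}{Q[\tilde Y_1\cdots\tilde Y_j]}.
\]
Since $Q'(y)\leq\tilde Q[y]$, the middle term is at most $\E\log\Lambda_{|Y|}$. We have $\E(\Lambda_j/\Lambda)=1$ for each $j$, and so $\E(\rho(|Y|)\Lambda_{|Y|}/\Lambda)\leq1$. By Jensen's inequality,
\[
\E\log\Lambda_{|Y|}\leq D(\tilde Q\|Q)-\E\log\rho(|Y|).
\]
Data processing gives $D(\tilde Q\|Q)\leq ND(q_t\|q)$, which proves \eqref{GJ}.

\medskip\noindent
{\bf 2.} The function $G_N$ is a polynomial, with
\begin{equation}\label{deriv}
G_N'(t)=\sum_{i=1}^N\E\big[g(A_ia^{2\ell}B_i)-2g(A_ia^\ell B_i)+g(A_iB_i)\big].
\end{equation}
Here $A_i$ and $B_i$ are independent copies of $X_{i-1}(q_t)$ and $X_{N-i}(q_t)$. We estimate the two parts of $g$ separately, and drop the index $i$.

The output of a word with law $q_t$, or of the word $a$, contains both letters with probability at least some $c>0$. By Wald's identity, the first and the last runs of $Y_A$, $Y_B$ and $Y_{a^j}$ therefore have mean length at most $c$. By Lemma~\ref{addit},
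\begin{align*}
\E\phi(Y_{Aa^jB})&=\E\phi(Y_A)+\E\phi(Y_{a^j})+\E\phi(Y_B)+O(1),\\
\E\phi(Y_{a^{2\ell}})&=2\,\E\phi(Y_{a^\ell})+O(1),
\end{align*}
uniformly in $j,\ell,t,N$. So $\phi$ contributes at least $-c$ to each term of \eqref{deriv}.

For the entropies, the chain rule gives
\[
H(Y_{Aa^jB}\mid A,B)=H(Y_A\mid A)+H(Y_{a^j})+H(Y_B\mid B)-h_j,
\]
where
\[
h_j=H\big(|Y_A|,|Y_{Aa^j}|\ \big|\ A,B,Y_{Aa^jB}\big)\geq0.
\]
By Lemma~\ref{period}, each term of \eqref{deriv} is thus at least $\frac12\log\ell-c-2h_\ell$.

Let $N$ be large, depending on $\ell$. If both $A$ and $B$ consist of at least $\sqrt N$ words, then $h_\ell\leq c$, by Lemma~\ref{sync} applied to each of the two cuts. For the other $O(\sqrt N)$ values of $i$, (F1) gives $h_\ell=O(\log N)$. Hence we can fix $\ell$ such that $G_N'(t)\geq N$ for all $t\in[0,t_0(\ell)]$ and all large $N$.

\medskip\noindent
{\bf 3.} Combining Step 2 with \eqref{GJ} and \eqref{JN}, we get
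\[
J(X_N(q_t))\geq Nm_qC+N(t-c_\ell\,t^2)-o(N).
\]
For small $t>0$ this contradicts \eqref{varlen}, because $\E|X_N(q_t)|=Nm_q$.
\end{proof}

\subsection{Proof of Corollary~\ref{gap}}

\begin{proof}
Since $\cJ$ is upper semi-continuous and $P^*$ is its only maximizer, it suffices to show that $P^*$ lies outside the closures of $\cF_k$ and $\cG$.

The set $\cF_k$ is closed. Indeed, it is a continuous image of the compact set of triples formed by a transition matrix, an invariant law and a map $f$. So Theorem~\ref{notmarkov} applies directly.

Suppose that $P_j\in\cG$ and $P_j\to P^*$. As $P^*$ is ergodic and $C>0$, all runs are finite $P^*$-a.s., and $P^*(X_0X_1=10)>0$. Given $X_0X_1=10$, prescribing the lengths of finitely many subsequent runs defines a cylinder event. The product form of these conditional probabilities therefore passes to the limit. The limiting run lengths have finite mean by Kac's formula. Thus $P^*\in\cG$, contradicting Theorem~\ref{notmarkov}.
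\end{proof}

\appendix

\section{Proof of Lemma~\ref{addit}}\label{appA}

\begin{proof}
{\bf 1.\ Finite-state sources.} Let $Q_s$ be the output law of $f(Z_1)f(Z_2)\cdots$ given $Z_0=s$. Then $Q$ is one of these laws. With positive probability the chain moves from $s$ to any given $s'$ while all letters on the way are deleted. Hence $Q_s\geq cQ_{s'}$ for all $s,s'$.

By the strong Markov property at the time of the $|u|$-th retention, $Q[uv]$ equals $Q[u]$ times an average of the numbers $Q_s[v]$. So $|\phi(uv)-\phi(u)-\phi(v)|\leq c$. Since $Q[0],Q[1]>0$, the linear bound on $\phi$ follows.

\medskip\noindent
{\bf 2.\ Independent runs.} Attach to each input run its number of retained letters. These counts are independent, with one law for each letter. An output run of $0$'s starts with an input run of $0$'s that has a positive count. It collects the counts of the following runs of $0$'s, until a run of $1$'s has a positive count and starts the next output run. Hence the output runs are independent, with laws $\hat q_0$ and $\hat q_1$.

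Retaining one letter from each of $j$ consecutive runs of the same letter, deleting the runs in between, and retaining a letter of the next run shows that $\hat q_0(j),\hat q_1(j)\geq c^j$.

Now $Q[y]$ is a product of a positive factor depending on the first letter, a factor $\hat q_b(j)$ for each run of letter $b$ and length $j$ other than the last, and a factor $\sum_{j'\geq j}\hat q_b(j')$ for the last run. This gives the linear bound on $\phi$. In the ratio $Q[uv]/(Q[u]Q[v])$ everything cancels, except for the first-letter factor of $v$ and the factors of the runs that touch the cut. This gives the second bound.
\end{proof}

\section{Proof of Lemma~\ref{sync}}\label{appB}

\begin{proof}
We prove the first bound. The second follows by exchanging left and right. The idea is to locate the cut with a likelihood test on each scale.

\medskip\noindent
{\bf 1.} Call a concatenation of $m$ words a \emph{block}. Let $Q_m$ be the output law of $X_m(q)$. For a block $x$ put
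\[
\psi(x,y)=\rho(|y|)\,\frac{W_x(y)}{Q_m(y)},
\]
with $\psi=0$ when $Q_m(y)=0$. For $x=X_m(q)$, the variable $\zeta=\log\psi(x,Y_x)$ has mean $J(X_m(q))-O(\log m)$, which tends to infinity by \eqref{JN}. Its negative part has a finite second moment, because $\P(W_x(Y_x)\leq e^{-s}Q_m(Y_x))\leq e^{-s}$ for all $s$ and $\E|Y_x|<\infty$.

Fix $m$ and $M$ with $\E\min(\zeta,M)\geq4$. Then choose $\eta$ so small that $(1+\eta)^m\leq2$, and that for blocks $x=X_m(q')$ the variable $\min(\zeta,M)$ still has mean at least $3$. Its variance is then at most $c$, and for every fixed word $y$,
\begin{equation}\label{psimean}
\E\,\psi(X_m(q'),y)\leq2\rho(|y|).
\end{equation}

\medskip\noindent
{\bf 2.} Let $1\leq r\leq N^{1/3}$. For large $N$ we can write $A=A'x_1\cdots x_r$, with independent blocks $x_1,\dots,x_r$. For a word $y$ put
\[
\Psi(y)=\sum\prod_{b=1}^r\psi(x_b,y_b),
\]
where the sum runs over all $(y_1,\dots,y_r)$ of total length at most $r^2$ such that $y$ ends with $y_1\cdots y_r$. Such a tuple is determined by its lengths. So \eqref{psimean} gives $\E\Psi(y)\leq2^r$ for every fixed $y$.

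Say that a position $j$ is \emph{accepted} when $\Psi\geq e^{2r}$ on the first $j$ letters of $Y_{AB}$. Put $K=|Y_A|$. By the inequalities of Markov and Chebyshev, with probability at least $1-c/r$ we have $|Y_{x_1\cdots x_r}|\leq r^2$ and $K$ is accepted.

Suppose that $|Y_{x_1\cdots x_r}|\leq r^2$ and $r^2<|j-K|\leq r^4$. Then the test at $j$ evaluates $\Psi$ either on one of the $r^4$ longest prefixes of $Y_{A'}$, or on one of the $r^4+1$ shortest prefixes of $Y_B$. These words are independent of $x_1,\dots,x_r$. Hence the probability that $|Y_{x_1\cdots x_r}|\leq r^2$ and some such $j$ is accepted is at most $3r^4\,2^re^{-2r}$.

\medskip\noindent
{\bf 3.} Let $\mathcal H$ be generated by the individual words of $A$, by $B$ and by $Y_{AB}$. The conditional law of $K$ given $\mathcal H$ depends only on $A$, $B$ and $Y_{AB}$. Let $K'$ be a conditionally independent copy of $K$ given $\mathcal H$. The set of accepted positions is $\mathcal H$-measurable, so $K'$ is also accepted with probability at least $1-c/r$. By Step 2,
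\[
\P\big(r^2<|K-K'|\leq r^4\big)\leq c/r.
\]
Multiply by $\log(1+r^4)$ and sum over the powers of two $r\leq N^{1/3}$. This covers all values $4<|K-K'|\leq N^{4/3}/16$. Larger values contribute $o(1)$ to $\E\log(1+|K-K'|)$, because $|K-K'|\leq|AB|$ and $\E|AB|\leq N^{1.1}$. Hence $\E\log(1+|K-K'|)\leq c$.

Finally, comparing with the law on $\mathbb Z$ proportional to $(1+|z|)^{-2}$, we get
\[
H(K\mid\mathcal H)=H(K\mid\mathcal H,K')\leq H(K-K')\leq c+2\,\E\log(1+|K-K'|)\leq c.\qedhere
\]
\end{proof}

\end{document}
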